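# Every hyperbolic variety is part of a definite determinantal variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real fibered morphism onto a smooth quasi-projective variety with real points acquires a positive Ulrich sheaf after components are added to its source. This fails over normal bases. Together with a version for linear projections, this answers both questions of Kummer and Shamovich. In particular, every hyperbolic polynomial, however singular, divides a definite symmetric determinant. We also prove that every smooth hyperbolicity cone is spectrahedral.

## 1. Introduction

Varieties are reduced and defined over $\mathbb R$ unless stated otherwise. They may be reducible. A finite surjective morphism is *real fibered* if every complex point lying over a real point is real. A variety $X\subset\mathbb P^d$ of pure dimension $k$ is *hyperbolic* with respect to a disjoint real linear space $E$ of dimension $d-k-1$ if the projection $X\to\mathbb P^k$ from $E$ is real fibered.

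A real form $h$ on $\mathbb R^{n+1}$ is *hyperbolic* with respect to $e$ if $h(e)\ne0$ and $t\mapsto h(b+te)$ has only real roots for every real $b$. It is *strictly hyperbolic* if these roots are simple for $b\notin\mathbb Re$, which excludes all real singularities of the projective hypersurface. The *hyperbolicity cone* $K$ is the closure of the component of $\{h\neq0\}$ containing $e$. A *pencil* is a matrix of linear forms. A cone is *spectrahedral* if it equals $\{A\succeq0\}$ for a real symmetric pencil $A$.

Let $g:Z\to Y$ be finite. A *positive $g$-Ulrich sheaf* is a coherent sheaf $\mathcal F$ with support $Z$ and $g_*\mathcal F\cong\mathcal O_Y^N$, together with a nondegenerate symmetric bilinear form on $g_*\mathcal F$. The form must be positive definite at every real point, and $g_*\mathcal O_Z$ must act by self-adjoint operators. By duality for finite morphisms, such a form is the same as a $g^!\mathcal O_Y$-valued form on $\mathcal F$, as in [KS, §5].

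### Previous results

Kummer and Shamovich [KS, Theorem 5.7] showed that positive Ulrich sheaves for linear projections correspond to definite symmetric determinantal representations. They also proved that a finite flat morphism of irreducible varieties with smooth target is real fibered if and only if some coherent sheaf of full support carries a nonzero positive *semidefinite* form [KS, Theorem 5.11].

One cannot demand a positive Ulrich sheaf on $X$ itself, by Brändén's example [Br]. They asked whether one exists after adding components, for smooth hyperbolic varieties [KS, Question 5.9] and for real fibered morphisms [KS, Question 5.13].

To my knowledge, the best general results so far are the following.

- For hyperbolic curves, definite representations were constructed by Helton–Vinnikov [HV] and Shamovich–Vinnikov [SV].
- Every **strictly** hyperbolic polynomial divides a definite symmetric determinant (Kummer [Ku1]).
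- The cone of every **strictly** hyperbolic polynomial is spectrahedral (Kummer–Netzer [KN], September 2026).
- If all nonzero boundary points of $K$ are smooth points of the hypersurface, then $K$ is a **projection** of a spectrahedral cone (Netzer–Sanyal [NS]). Scheiderer [Sc] obtained second-order cone lifts, even for Nash-smooth boundaries.
- Some hyperbolicity cones are not spectrahedral (OpenAI [OA], September 2026). Thus the generalized Lax conjecture is false.

### New results

**Theorem 1.** *Let $Y$ be a smooth irreducible quasi-projective variety with $Y(\mathbb R)\neq\emptyset$. Let $f:X\to Y$ be finite and surjective, with every irreducible component of $X$ dominating $Y$. The following are equivalent.*

1. *$f$ is real fibered.*
2. *$X$ has a closed embedding over $Y$ into a variety $Z$ such that $g:Z\to Y$ is finite and flat and $Z$ carries a positive $g$-Ulrich sheaf.*

*Such a $g$ is automatically real fibered. The implication $(1)\Rightarrow(2)$ fails for a flat double cover of a normal surface, even if $g$ is not required to be flat.*

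This answers Question 5.13: yes over these smooth bases, and no in general. There is no assumption on the singularities of $X$ or on the flatness of $f$.

**Theorem 2.**

*(a) Every form $h$ that is hyperbolic with respect to $e$ divides $\det A$ for some real symmetric pencil $A$ with $A(e)\succ0$.*

*(b) Every variety $X\subset\mathbb P^d$ that is hyperbolic with respect to $E$ is a union of components of a reduced complete intersection $Z\subset\mathbb P^d$ that is hyperbolic with respect to $E$ and carries a positive Ulrich sheaf for the projection from $E$.*

Part (a) removes the strictness hypothesis from [Ku1]. Part (b) answers Question 5.9 affirmatively, without its smoothness hypothesis. By [KS, Theorem 5.7], $Z$ has an admissible real symmetric determinantal representation that is definite at $E$.

We can also control the cone of the pencil. Assume that $K$ contains no line. This is no loss of generality, because $h$ is invariant under translation by $K\cap(-K)$ [Gå]. Let $V(h)$ be the reduced projective hypersurface of $h$. Call $a\in\partial K\setminus\{0\}$ *round* if $[a]$ is a smooth point of $V(h)$ and lies on no real line contained in $V(h)$.

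**Theorem 3.** *Let $\Gamma_0\subset\operatorname{int}K$ be compact, and let $\Gamma_1$ be a compact set of round points. The pencil in Theorem 2(a) can be chosen so that*
$$\Gamma_0\cup\Gamma_1\subset\{A\succeq0\}\subset K.$$
*In particular, if all nonzero boundary points of $K$ are smooth points of $V(h)$, then $K$ is spectrahedral.*

The last statement removes the projection from [NS] and contains the theorem of [KN]. It allows arbitrary real singularities away from $\partial K$. To see that the hypothesis is weaker than strict hyperbolicity, take positive definite quadratic forms $q_1,q_2$ with $q_1-q_2$ indefinite. The irreducible quartic in $t$ with roots $\pm\sqrt{q_1}\pm\sqrt{q_2}$ has a smooth cone but is not strictly hyperbolic.

For arbitrary $h$, Theorem 3 preserves any prescribed compact subset of $\operatorname{int}K$. By [OA], one cannot always preserve the whole interior.

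### Method

Kummer and Netzer obtain pencils as Hermitian Gram matrices of fields of real hyperplanes on the complex hypersurface. We use this idea, and Section 5 follows their scheme of gluing, approximation and factoring out a zero. Their initial field comes from [Ku1] and so requires strict hyperbolicity.

The main new point is that such fields always exist on a *resolution of singularities* (Proposition 4), and that flatness makes them algebraic (Lemma 6). Blow-ups were used earlier by Kurdyka and Paunescu [KP] to make the roots of hyperbolic polynomials analytic. Here we must also control the nonreal points of the exceptional divisors.

The zero-dimensional cases of all the theorems are immediate with diagonal matrices, so we omit them.

## 2. Hyperplane fields on a resolution

We use Hironaka's theorem in the following form ([Hi, Main Theorem I*]; see also [BM]).

> Every irreducible variety $X$ admits a sequence of blow-ups $X_\ell\to\dots\to X_0=X$ over $\mathbb R$, with $X_\ell$ smooth, such that each centre $C_i$ is smooth, lies in the singular locus of $X_i$, and $X_i$ is normally flat along $C_i$.

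Where $X$ is a hypersurface in a smooth variety $M$, each $X_i$ is its strict transform in the corresponding blow-up of $M$. Normal flatness then says that the multiplicity of $X_i$ is locally constant along $C_i$.

Fix such a sequence. Put $W=X_\ell(\mathbb C)$, and let $\pi:W\to X(\mathbb C)$ be the resulting map. For $p\in W$, let $\mathcal C_p$ be the ring of germs at $p$ of real-valued real-analytic functions. We pull functions back to $W$ without changing notation.

Local holomorphic coordinates are called *real* if they commute with conjugation. If $\varphi$ is a holomorphic germ at a point of $\mathbb R^k$ and is real on $\mathbb R^k$, then $\operatorname{Im}\varphi$ vanishes on $\mathbb R^k$. Hence, as real-analytic germs,
$$\operatorname{Im}\varphi(x)\in(\operatorname{Im}x_1,\dots,\operatorname{Im}x_k).\tag{1}$$

**Proposition 4.** *Let $X$ be a hypersurface in a smooth variety $M$, and let $(x_1,\dots,x_k,y)$ be real coordinates on $M$ at $b\in X(\mathbb R)$. Assume:*

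*(H) near $b$, every point of $X(\mathbb C)$ with real $x$ has real $y$.*

*Then for every $p\in\pi^{-1}(b)$,*
$$\operatorname{Im}y\in I:=(\operatorname{Im}x_1,\dots,\operatorname{Im}x_k)\,\mathcal C_p .$$

*Proof.* Centre the coordinates at $b$. By (H), the $y$-axis is not contained in $X$. So $X$ has a real Weierstrass equation
$$P=y^m+a_1(x)y^{m-1}+\dots+a_m(x),\qquad a_j(0)=0,$$
whose roots are all real for small real $x$. If $m=1$, the claim follows from (1). Assume $m\geq2$.

The sum of the squares of the roots is $a_1^2-2a_2$. For real $x$ it is nonnegative, and it vanishes at $0$, so it is $O(|x|^2)$. Every root is therefore $O(|x|)$, and $a_j$ vanishes to order at least $j$. Thus $m$ is the multiplicity of $X$ at $b$.

We use induction on $\ell$. If $\ell=0$, the multiplicity is $1$, a case already treated. If $b\notin C_0$, the first blow-up is an isomorphism near $b$, and the induction hypothesis applies directly. So let $b\in C_0$.

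By (1), neither (H) nor the conclusion is affected if we replace $y$ by $y+a_1/m$ or make a real change of the coordinates $x$. We may thus assume $a_1=0$. Since $P$ has order $m$ along $C_0$, the function $\partial_y^{m-1}P=m!\,y$ vanishes on $C_0$. After a real change of $x$, we have
$$C_0=\{x_1=\dots=x_s=y=0\}$$
near $b$. Here $s\ge1$, because $\dim C_0<k$. Moreover $P\in(x_1,\dots,x_s,y)^m$, so $a_j\in(x_1,\dots,x_s)^j$.

Let $b'\in X_1(\mathbb C)$ be the image of $p$. It is a normal direction to $C_0$ at which the initial form of $P$ vanishes. This form contains $y^m$, so $b'$ is not the direction of the $y$-axis. After permuting $x_1,\dots,x_s$, it lies in the chart
$$x_1=t,\qquad x_i=tu_i\ \ (2\le i\le s),\qquad x_i=u_i\ \ (i>s),\qquad y=ty'.$$
In this chart $X_1$ has the equation $P'=t^{-m}P$. It is monic in $y'$, with real holomorphic coefficients in $(t,u)$. We claim that
$$\operatorname{Im}y'\in J:=(\operatorname{Im}t,\operatorname{Im}u_2,\dots,\operatorname{Im}u_k)\,\mathcal C_p.\tag{2}$$

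If some $u_i(b')$ is nonreal, then $J$ is the unit ideal and (2) holds. Otherwise, consider real $(t,u)$ near $(0,u(b'))$. The roots of $P'(t,u,\cdot)$ are real for $t\ne0$, and by continuity also for $t=0$. Hence $b'$ is real and $X_1$ satisfies (H) at $b'$. The induction hypothesis gives (2).

Finally, $\operatorname{Im}t\in I$ and $\operatorname{Im}u_i\in I$ for $i>s$. For $2\le i\le s$,
$$\operatorname{Re}t\,\operatorname{Im}u_i=\operatorname{Im}x_i-\operatorname{Re}u_i\,\operatorname{Im}t\in I.$$
Thus $(\operatorname{Re}t)J\subset I$. By (2),
$$\operatorname{Im}y=\operatorname{Re}t\,\operatorname{Im}y'+\operatorname{Re}y'\,\operatorname{Im}t\in I.\qquad\square$$

Now let $X\subset\mathbb P^n$ be closed and irreducible. A *hyperplane field* on an open subset of $W$ is a map $\sigma$ into the real dual space $(\mathbb R^{n+1})^*$ such that
$$\sigma(q)\cdot z=0\qquad\text{whenever }[z]=\pi(q).$$
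The pairing is extended complex linearly in $z$. We allow $\sigma$ to vanish.

**Corollary 5.** *Let $a\in\mathbb R^{n+1}\setminus\{0\}$. Suppose that projection from $[a]$ maps $X\setminus\{[a]\}$ into a smooth irreducible variety $Y\subset\mathbb P^{n-1}$ with $\dim Y=\dim X$, and that every point with real image is real. Then near each $p\in W$ with $\pi(p)\ne[a]$ there is a real-analytic hyperplane field $\sigma$ with $\sigma\cdot a=1$.*

*Proof.* Choose real linear coordinates $(x_0,\dots,x_{n-1},y)$ with $a=(0,\dots,0,1)$ and $x_0(p)\neq0$. Work in the chart $x_0=1$. We claim that
$$\operatorname{Im}y=\sum_{j\geq1}c_j\operatorname{Im}x_j\qquad\text{for some }c_j\in\mathcal C_p.$$
This is clear if some $x_j(p)$ is nonreal. Otherwise $\pi(p)$ is real, and near it $X$ is a hypersurface in $Y\times\mathbb A^1$. A subset of the $x_j$, together with $y$, gives real coordinates on $Y\times\mathbb A^1$ satisfying (H). Proposition 4 proves the claim.

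Now $c_0=y-\sum_{j\ge1}c_jx_j$ is real-valued. Take $\sigma=(-c_0,\dots,-c_{n-1},1)$. $\square$

## 3. From hyperplane fields to matrices

Let $X\subset\mathbb P^n$ be closed and irreducible, with a smooth real point. Then $W$ is a connected smooth complex projective variety. Embed it in $\mathbb P^r(\mathbb C)$, with coordinates $w$ and homogeneous coordinate ring $S=\bigoplus S_N$.

Let $\mathcal A$ be the algebra of real-valued functions on $W$ of the form $R(w,\bar w)/|w|^{2N}$, where $R$ is a polynomial of bidegree $(N,N)$. It contains the constants and separates points. By the Stone–Weierstrass theorem, it is dense in $C(W,\mathbb R)$.

Let $\mathcal M$ be the $\mathcal A$-module of hyperplane fields on $W$ with entries in $\mathcal A$.

**Lemma 6.** *Every germ at $p$ of a real-analytic hyperplane field is a $\mathcal C_p$-linear combination of elements of $\mathcal M$.*

*Proof.* Let $\overline W$ be the conjugate variety. The variety
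$$U=\Big\{(w,w')\in W\times\overline W:\ \sum w_iw_i'\ne0\Big\}$$
is affine, being the complement of a hyperplane section in the Segre embedding. Restriction along $q\mapsto(q,\bar q)$ identifies its coordinate ring with $\mathcal A\otimes\mathbb C$. It also identifies the ring of holomorphic germs at $(p,\bar p)$ with $\mathcal C_p\otimes\mathbb C$. The analytic local ring of a complex variety is flat over the algebraic one [Se]. Hence $\mathcal C_p\otimes\mathbb C$ is flat over $\mathcal A$, and so is its direct summand $\mathcal C_p$.

Near $p$, write $\pi=[f_0:\dots:f_n]$ with $f_j\in S_N$ and, say, $f_0(p)\ne0$. The condition of being a hyperplane field near $p$ is
$$\sum_j\sigma_j\,f_j\bar f_0/|w|^{2N}=0.$$
Its real and imaginary parts are two homogeneous linear equations over $\mathcal A$. Their solutions over $\mathcal A$ form $\mathcal M$, because $\{f_0\ne0\}$ is dense in $W$. By flatness, these generate the solutions over $\mathcal C_p$. $\square$

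Let $v_N$ be a column vector whose entries form a basis of $S_N$. We use the following form of polarization, with $v_N$ dehomogenized in a chart:
$$v_N^*\,G=0\text{ for a local holomorphic vector }G\quad\Longrightarrow\quad G=0.\tag{3}$$
Indeed, comparing power series gives $v_N(q')^*G(q)=0$ for independent nearby points $q,q'$. The vectors $v_N(q')$ span, since $W$ is irreducible.

It follows that each $F\in\mathcal A$ has, for all large $N$, a unique Hermitian *Gram matrix* $H_N(F)$ with
$$|w|^{2N}F=v_N^*H_N(F)v_N.$$
It depends linearly on $F$. We have $H_N(F)\succeq0$ if and only if $|w|^{2N}F=\sum|g_i|^2$ for some $g_i\in S_N$. In that case its rank is the dimension of the span of the $g_i$. In particular, $H_N(1)\succ0$, and
$$H_N(F)\succeq0\quad\Longrightarrow\quad H_{N+1}(F)\succeq0.\tag{4}$$

Quillen's theorem ([Qu]; see also [CD]) states that if a polynomial $R(w,\bar w)$ of bidegree $(D,D)$ is positive on $\mathbb C^{r+1}\setminus\{0\}$, then $|w|^{2N}R$ is a sum of squared moduli of holomorphic forms for all large $N$. The following consequence is standard.

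**Lemma 7.** *If $F\in\mathcal A$ is positive on $W$, then $H_N(F)\succ0$ for all large $N$.*

*Proof.* Let $g_1,g_2,\dots$ be finitely many homogeneous generators of the ideal of $W$, and put
$$\Delta=\sum_i|g_i|^2/|w|^{2\deg g_i}.\tag{5}$$
Extend $F$ to $\mathbb P^r(\mathbb C)$ by a formula defining it. By compactness, $F+\lambda\Delta-\varepsilon$ is positive there for suitable $\lambda,\varepsilon>0$. Quillen's theorem gives $H_N(F)\succeq\varepsilon H_N(1)\succ0$ for large $N$. $\square$

**Lemma 8.** *Let $\sigma\in\mathcal M$. For large $N$, the Hermitian pencil $H(a)=H_N(\sigma\cdot a)$, extended complex linearly, satisfies*
$$H(z)v_N(q)=0\qquad\text{whenever }[z]=\pi(q).$$
*There is a real symmetric pencil $A$ such that $\det A$ vanishes on $X$ and, for real $a$, the matrices $A(a)$ and $H(a)$ have the same set of eigenvalues.*

*Proof.* We have $v_N(q)^*H(z)v_N(q)=|w|^{2N}\sigma(q)\cdot z=0$. Choose $z$ locally holomorphic in $q$ and apply (3). Since $v_N(q)\neq0$, it follows that $\det H$ vanishes on $X$. For real $a$, put
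$$A(a)=\begin{pmatrix}\operatorname{Re}H(a)&-\operatorname{Im}H(a)\\ \operatorname{Im}H(a)&\operatorname{Re}H(a)\end{pmatrix}.$$
This matrix has the eigenvalues of $H(a)$ with doubled multiplicities. In particular $\det A=(\det H)^2$. $\square$

## 4. Proofs of Theorems 1 and 2

In the next two propositions, $Y$ is smooth, irreducible and projective with $Y(\mathbb R)\ne\emptyset$, and $L$ is a very ample line bundle on $Y$. The variety $X$ is finite and real fibered over $Y$, and all its components dominate $Y$. We write $\operatorname{Tot}$ for the total space of a vector bundle.

**Proposition 9.** *Let $X\subset\operatorname{Tot}(L)$, and let $y$ be the fibre coordinate. There is a symmetric matrix $B$ with entries in $H^0(Y,L)$ such that $\det(yI-B)$ vanishes on $X$.*

*Proof.* By taking block sums, we may assume that $X$ is irreducible. The map $X\to Y$ is étale over a dense open set. This set has real points, because $Y(\mathbb R)$ is Zariski dense. Hence $X$ has a smooth real point, and Section 3 applies.

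Embed $Y$ in $\mathbb P^{n-1}$ by $L$. Then $\operatorname{Tot}(L)$ is the cone over $Y$ in $\mathbb P^n$ with its vertex $[e]$ removed, where $e=(0,\dots,0,1)$. By Corollary 5 and Lemma 6, for each $p\in W$ there is $\sigma_p\in\mathcal M$ with $\sigma_p(p)\cdot e\neq0$.

By compactness, there are finitely many $\sigma_i\in\mathcal M$ such that the functions $\sigma_i\cdot e$ have no common zero. Then
$$\sigma=\sum_i(\sigma_i\cdot e)\,\sigma_i\in\mathcal M$$
satisfies $\sigma\cdot e>0$ on $W$. Lemmas 7 and 8 give a real symmetric pencil $A$ with $A(e)\succ0$ whose determinant vanishes on $X$. After a congruence, $A(e)=I$, that is, $A=yI-B$. $\square$

**Proposition 10.** *Let $X\subset\operatorname{Tot}(L^{\oplus c})$, with fibre coordinates $y_1,\dots,y_c$. There are monic polynomials $P_i$, with $j$-th coefficient in $H^0(Y,L^j)$, such that the scheme*
$$Z=\{P_1(y_1)=\dots=P_c(y_c)=0\}$$
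*is reduced, contains $X$, and carries a positive Ulrich sheaf for the finite flat morphism $g:Z\to Y$.*

*Proof.* Apply Proposition 9 to the image of $X$ under the $i$-th projection to $\operatorname{Tot}(L)$. This gives a symmetric matrix $B_i$, say of size $N_i$. In a local trivialization of $L$, let $P_i$ be its minimal polynomial over $\mathbb R(Y)$.

The field $\mathbb R(Y)$ can be ordered, and $B_i$ is diagonalizable over a real closure. So $P_i$ is separable. It is a monic factor of the characteristic polynomial, so its coefficients are regular by normality of $Y$. They glue to sections of the powers of $L$.

The algebra $g_*\mathcal O_Z$ is locally free, and its generic fibre is a tensor product of étale algebras. Hence $Z$ is reduced. The characteristic polynomial of $B_i$ divides a power of $P_i$, and $X$ is reduced. Hence $X\subset Z$.

Let $y_i$ act on $\mathcal O_Y^{N_1}\otimes\dots\otimes\mathcal O_Y^{N_c}$ by
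$$I\otimes\dots\otimes B_i\otimes\dots\otimes I.$$
These matrices are symmetric, commute, and satisfy the equations of $Z$. They therefore make the trivial bundle into $g_*\mathcal F$ for a coherent sheaf $\mathcal F$ on $Z$, with $g_*\mathcal O_Z$ self-adjoint for the standard form.

At each complex point of $Z$, the value of $y_i$ is an eigenvalue of $B_i$. A tensor product of corresponding eigenvectors is a joint eigenvector. Thus $\mathcal F$ has support $Z$. $\square$

Taking $\deg g$ copies of $\mathcal F$ makes the rank of $g_*\mathcal F$ a multiple of $\deg g$, as in the convention of [KS].

**Proof of Theorem 1.**

*$(2)\Rightarrow(1)$.* Let $t$ be a local section of $g_*\mathcal O_Z$, and let $u\in Y(\mathbb R)$. Since $\mathcal F$ has full support, the values of $t$ at the complex points over $u$ are eigenvalues of its action on the fibre of $g_*\mathcal F$ at $u$. This action is self-adjoint for a positive definite form, so the values are real. Hence $g$ is real fibered, and so is $f$.

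*$(1)\Rightarrow(2)$ for projective $Y$.* Choose a very ample $L$ such that $f_*\mathcal O_X\otimes L$ is generated by global sections $y_1,\dots,y_c$. They define a closed embedding $X\to\operatorname{Tot}(L^{\oplus c})$. Apply Proposition 10.

*$(1)\Rightarrow(2)$ in general.* Choose a smooth projective compactification $Y'$ of $Y$. By Zariski's main theorem, $X$ is a dense open subset of a variety $X'$ that is finite over $Y'$. Since $f$ is finite, $X$ is the whole preimage of $Y$. It suffices to show that $X'\to Y'$ is real fibered, for then we can apply the projective case and restrict to $Y$.

Let $U\subset Y'$ be open and affine, and let $t$ be a regular function on its preimage. The characteristic polynomial $\chi$ of $t$ on the generic fibre has coefficients in $\mathcal O(U)$ by normality, and $\chi(t)=0$. Over a dense Zariski open subset of $U\cap Y$, the roots of $\chi$ are the values of $t$ on the fibres. They are therefore real at the real points of that subset. Those points are dense in $U(\mathbb R)$, since $U$ is smooth. By continuity, $\chi$ has only real roots at every point of $U(\mathbb R)$. Thus every such $t$ takes real values over $U(\mathbb R)$, as required.

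*The counterexample.* Let $Y=\{x^2+y^2=z^3\}\subset\mathbb A^3$, a normal surface. Let $X=\{x^2+y^2=t^6\}$ be its flat double cover given by $z=t^2$. Both are irreducible. The cover is real fibered, because $z\ge0$ on $Y(\mathbb R)$.

Suppose that $X$ embeds over $Y$ into a finite $Y$-scheme $Z$ with a positive Ulrich sheaf. Lift $t$ to a function on the affine scheme $Z$. It acts by a matrix $T$ with entries in $\mathcal O(Y)$. As above, every real $s$ is an eigenvalue of
$$T(s^3,0,s^2)=T(0)+O(s^2).$$
But $T(0)$ is self-adjoint for a positive definite form, hence diagonalizable. So $\|(sI-T(0))^{-1}\|=O(1/|s|)$, and $sI-T(s^3,0,s^2)$ is invertible for small $s\neq0$. This is a contradiction. $\square$

**Proof of Theorem 2.** For (a), identify $\mathbb P^n\setminus\{[e]\}$ with $\operatorname{Tot}(\mathcal O_{\mathbb P^{n-1}}(1))$ and apply Proposition 9 to $V(h)$. By the Nullstellensatz, $h$ divides a power of $\det(yI-B)$. This power is the determinant of a block sum.

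For (b), identify $\mathbb P^d\setminus E$ with $\operatorname{Tot}(\mathcal O_{\mathbb P^k}(1)^{\oplus(d-k)})$ and apply Proposition 10. The $P_i$ are $d-k$ homogeneous polynomials with no common zero on $E$. So $Z$ is a complete intersection in $\mathbb P^d$. It is hyperbolic by Theorem 1. $\square$

**Corollary 11.** *Let $D\geq1$ and $P=t^m+\sum_{j=1}^m a_jt^{m-j}$, with $a_j\in\mathbb R[x_1,\dots,x_k]$ of degree at most $jD$. Suppose that $P(x,\cdot)$ has only real roots for all $x\in\mathbb R^k$. Then $P$ divides the characteristic polynomial of a symmetric matrix whose entries are real polynomials of degree at most $D$.*

*Proof.* The homogenization of $P$ defines a hypersurface in $\operatorname{Tot}(\mathcal O_{\mathbb P^k}(D))$, which is real fibered by continuity. Apply Proposition 9 to its reduction, and take a block sum as above. $\square$

For earlier results in one variable see [Ha], and for simple roots see [Ku2].

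## 5. Proof of Theorem 3

### A positive function with one zero

Keep the notation of Section 3. The next lemma adapts a step of [KN] to $W$. The geometric series in its proof is a variant of the "basic lemma" on sums of squares discussed in [BSS].

**Lemma 12.** *Let $F\in\mathcal A$ and $p\in W$. Suppose that $F(q)\ge c\operatorname{dist}(q,p)^2$ on $W$ for some $c>0$, and that $H_N(F)v_N(p)=0$ for some $N$. Then, for all large $N$, the matrix $H_N(F)$ is positive semidefinite of corank one.*

*Proof.* After a unitary change of coordinates, $p=[1:0:\dots:0]$. Put $\omega=(w_1,\dots,w_r)^T$. Diagonalizing $H_N(F)$ writes $|w|^{2N}F$ as a signed sum of squared moduli of forms vanishing at $p$. These forms lie in the ideal $(w_1,\dots,w_r)$. Hence
$$F=\omega^*G\,\omega/|w|^2$$
for a Hermitian matrix $G$ over $\mathcal A\otimes\mathbb C$. The lower bound on $F$ shows that $G(p)$ is positive definite on $T_pW\subset\mathbb C^r$.

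In the same way, the function (5) can be written as $\Delta=\omega^*G'\omega/|w|^2$. Here $G'(p)$ is the Hermitian form $\sum_i|d_pg_i|^2$, which is positive semidefinite with kernel $T_pW$. Since $\Delta=0$ on $W$, we may add a large multiple of $G'$ to $G$. So we may assume $G(p)\succ0$.

Choose a real basis $(\xi_i\xi_i^*)$ of the Hermitian $r\times r$ matrices whose sum is $G(p)$. Such a basis is obtained from any basis of positive semidefinite rank-one matrices by a congruence. Expanding $G$ in it gives
$$F=\sum_i\gamma_if_i,\qquad f_i=|\xi_i^*\omega|^2/|w|^2,\qquad \gamma_i\in\mathcal A,\quad\gamma_i(p)>0.$$
Rescale the $\xi_i$ and $\gamma_i$ so that $u=\sum f_i\le\frac12$. The function $u$ vanishes only at $p$. For $M\geq1$, put
$$\gamma_i'=(1-u)^M\gamma_i+F\sum_{j=0}^{M-1}(1-u)^j.$$
Then $\sum\gamma_i'f_i=F$. On an open neighbourhood of $p$ where all $\gamma_i$ are positive, all $\gamma_i'$ are positive. On its compact complement, the first term tends uniformly to zero and the second is at least $\min F>0$. So for large $M$, every $\gamma_i'$ is positive on $W$.

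By Lemma 7, for large $N$ we have $|w|^{2N-2}\gamma_i'=\sum_j|g_{ij}|^2$, where for each $i$ the $g_{ij}$ span $S_{N-1}$. Therefore
$$|w|^{2N}F=\sum_{i,j}|g_{ij}\,\xi_i^*\omega|^2.$$
The forms $g_{ij}\,\xi_i^*\omega$ span the hyperplane of $S_N$ consisting of the forms that vanish at $p$. $\square$

### The geometry of round points

By Gårding [Gå], $K$ is convex, its interior is the component of $\{h\ne0\}$ containing $e$, and $h$ is hyperbolic with respect to every interior point. By Hurwitz's theorem, for $a\in K$ and real $b$, the polynomial $h(b+ta)$ is either zero or has only real roots. Consequently:

**(R)** If $a$ is an interior point or a round point, every real line through $[a]$ meets $V(h)$ only in real points.

Choose a linear form $\tau$ that is positive on $K\setminus\{0\}$. We rescale $e$ and all points of $\Gamma_0\cup\Gamma_1$ to lie in $\{\tau=1\}$, and identify them with projective points. Add $e$ to $\Gamma_0$, and put $\Gamma=\Gamma_0\cup\Gamma_1$.

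A nontrivial segment in $\partial K\cap\{\tau=1\}$ spans a line in $V(h)$, so it contains no round point. It follows that
$$\operatorname{conv}\Gamma\subset\operatorname{int}K\cup\Gamma_1.\tag{6}$$

Let $b\in\partial K\cap\{\tau=1\}$ be a smooth point of $V(h)$. Choose real affine coordinates $(x,y)$ on $\{\tau=1\}$, centred at $b$, in which $V(h)$ is locally the graph
$$y=\varphi(x)=\tfrac12x^TQx+O(|x|^3).$$
The interior of $K$ contains exactly one of the two local sides of this graph. So we may assume that $K$ is locally $\{y\ge\varphi(x)\}$.

If $b$ is round, then
$$Q\succ0.\tag{7}$$
This fact appears in [NS]; here is a short proof. For real $\xi\ne0$, put $\psi(s)=\varphi(s\xi)/s$. This germ vanishes at $0$, and it is not identically zero because $b$ is round. If $\psi(s)$ is real for a small complex $s$, then $(s\xi,s\psi(s))$ is a point of $V(h)$ on a real line through $b$. By (R), $s$ is real. This is possible only if the zero of $\psi$ is simple. So $\xi^TQ\xi\ne0$, and convexity gives (7).

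### A field that is positive on $\Gamma$

Let $X$ be an irreducible component of $V(h)$. It has a smooth real point, as in the proof of Proposition 9. Let $W$, $\pi$ and $\mathcal M$ be as before. For $q\in W$ and $a\in\Gamma$, let $\delta(q,a)$ be the Fubini–Study distance from $\pi(q)$ to $a$.

Each $b\in\Gamma\cap X$ is round, and $X=V(h)$ near $b$. The map $\pi$ is an isomorphism over a neighbourhood of $b$, so $x$ is a holomorphic coordinate on $W$ there. Write $\zeta(x)=(x,\varphi(x))$, regarded as a vector in $\mathbb C^{n+1}$. The points of $\Gamma$ near $b$ belong to $\Gamma_1$, and hence have the form $\zeta(\xi)$ with $\xi$ real.

**Lemma 13.** *There are $\sigma\in\mathcal M$ and $c>0$ such that $\sigma(q)\cdot a\ge c\,\delta(q,a)^2$ on $W\times\Gamma$.*

*Proof.* **Step 1: an upper bound for every field.** Let $\sigma$ be a real-analytic hyperplane field near the point over $b\in\Gamma\cap X$. Differentiate $\sigma(x)\cdot\zeta(x)=0$ at a real point $\xi$ in a purely imaginary direction, and take imaginary parts. This gives $\sigma(\xi)\cdot d_\xi\zeta=0$. Therefore
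$$\sigma(x)\cdot\zeta(\xi)=\big(\sigma(x)-\sigma(\xi)\big)\cdot\big(\zeta(\xi)-\zeta(x)\big)+\sigma(\xi)\cdot\big(\zeta(\xi)-\zeta(x)\big)=O(|x-\xi|^2),\tag{8}$$
uniformly for small complex $x$ and small real $\xi$. By compactness, every $\sigma\in\mathcal M$ satisfies
$$|\sigma(q)\cdot a|\le C_\sigma\,\delta(q,a)^2\qquad\text{on }W\times\Gamma.\tag{9}$$

**Step 2: local fields.** We show that near each $p\in W$ some real-analytic hyperplane field satisfies the required lower bound for all $a\in\Gamma$.

Suppose first that $\pi(p)\notin\Gamma$, and put $V_p=\{\sigma(p):\sigma\in\mathcal M\}$. Let $a\in\operatorname{conv}\Gamma$. By (6) and (R), we have $a\ne\pi(p)$, and Corollary 5 applies with $Y=\mathbb P^{n-1}$. By Lemma 6, some element of $V_p$ is nonzero on $a$. So the compact convex set $\operatorname{conv}\Gamma$ is disjoint from the linear space $V_p^\perp$. By separation, there is $\sigma\in\mathcal M$ with $\sigma(p)\cdot a>0$ for all $a\in\Gamma$. The lower bound holds near $p$ by continuity.

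Now suppose that $\pi(p)=b\in\Gamma$. We interpolate $\varphi$ at $x$ and $\bar x$, as in Kergin interpolation [Ke]. Put
$$D(x)=\int_0^1\nabla\varphi\big(\bar x+s(x-\bar x)\big)\,ds.$$
The substitution $s\mapsto1-s$ shows that $D(x)$ is real. Since $D(x)^T(x-\bar x)=\varphi(x)-\varphi(\bar x)$, the number $\varphi(x)-D(x)^Tx$ is also real. Hence the formula
$$\sigma(x)\cdot(\xi,\eta)=\eta-\varphi(x)-D(x)^T(\xi-x),$$
for points $(\xi,\eta)$ of $\{\tau=1\}$, defines a real-analytic hyperplane field.

By (8), the function $\Psi(x,\xi)=\sigma(x)\cdot\zeta(\xi)$ vanishes to second order along $x=\xi$. Since $D(x)=Q\operatorname{Re}x+O(|x|^2)$, its quadratic part at the origin is
$$\tfrac12(\xi-\bar x)^TQ(\xi-x).$$
By (7) and Taylor's formula in the variable $x-\xi$, we get $\Psi(x,\xi)\ge c|x-\xi|^2$ near the origin. This is the required bound for $a$ near $b$.

Moreover, $\sigma(0)$ defines the supporting hyperplane of $K$ at $b$. Since $b$ is round, $\sigma(0)\cdot a>0$ for all $a\in\Gamma\setminus\{b\}$. By compactness, the bound holds for the remaining $a$ after shrinking the neighbourhood of $p$.

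**Step 3: gluing.** Express the local fields by Lemma 6, and combine finitely many of them with a continuous partition of unity. We obtain finitely many $\sigma_i\in\mathcal M$, continuous real functions $\rho_i$ on $W$, and $c>0$ with
$$\sum_i\rho_i(q)\,\sigma_i(q)\cdot a\ge2c\,\delta(q,a)^2\qquad\text{on }W\times\Gamma.$$
Choose $\rho_i'\in\mathcal A$ with $\sum_iC_{\sigma_i}\|\rho_i-\rho_i'\|_\infty\le c$. By (9), the field $\sigma=\sum\rho_i'\sigma_i$ has the required property. $\square$

### End of the proof

Take $\sigma$ from Lemma 13. We claim that each $a\in\Gamma$ has a neighbourhood in $\Gamma$ on which $H_N(\sigma\cdot a')\succeq0$ for one value of $N$.

If $a\notin X$, then $\sigma\cdot a>0$ on $W$. Lemma 7 gives $H_N(\sigma\cdot a)\succ0$ for large $N$, and this is an open condition in $a$.

If $a\in X$, let $p$ be its unique preimage in $W$. By Lemmas 13 and 8, the function $\sigma\cdot a$ satisfies the hypotheses of Lemma 12 at $p$. So $H_N(\sigma\cdot a)$ is positive semidefinite of corank one for some $N$. For nearby $a'\in\Gamma$, all but at most one of the eigenvalues of $H_N(\sigma\cdot a')$ are positive. Such $a'$ lie on $X$, so the remaining eigenvalue is zero by Lemma 8. This proves the claim.

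By compactness and (4), one $N$ works on all of $\Gamma$. We take it so large that $H_N(\sigma\cdot e)\succ0$. Lemma 8 gives a real symmetric pencil that is positive definite at $e$, positive semidefinite on $\Gamma$, and singular on $X$.

Let $A$ be the block sum of these pencils over the irreducible factors of $h$, repeated according to multiplicity. Then $h$ divides $\det A$, and $\Gamma\subset\{A\succeq0\}$. The convex set $\{A\succ0\}$ contains $e$ and no zero of $h$, so it lies in $K$. Its closure $\{A\succeq0\}$ therefore lies in $K$ as well.

Finally, suppose that all nonzero boundary points of $K$ are smooth points of $V(h)$. Let $\Gamma_1=\partial K\cap\{\tau=1\}$, and let $\Lambda\subset V(h)$ be a real line. The set $\Lambda(\mathbb R)\cap\Gamma_1$ is closed in $\Lambda(\mathbb R)$. It is also open, because $V(h)(\mathbb R)$ coincides with $\Gamma_1$ near each point of $\Gamma_1$. It is not the whole line, since the line meets $\{\tau=0\}$. So it is empty, and all points of $\Gamma_1$ are round.

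The compact set $\Gamma_1$ generates $K$ as a convex cone. Hence the pencil constructed above satisfies $\{A\succeq0\}=K$. $\square$

The proofs give no bound on the size of the matrices.
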